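\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,geometry,hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\Ql{\mathbb{Q}_\ell}
\newcommand\calA{\mathcal{A}}
\newcommand\calG{\mathcal{G}}
\newcommand\calK{\mathcal{K}}
\newcommand\calO{\mathcal{O}}
\newcommand\calS{\mathcal{S}}
\newcommand\calV{\mathcal{V}}
\newcommand\calW{\mathcal{W}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
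\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{deffa}[lem]{Definition}
\newcommand{\unit}[1]{\vspace{.5em}\noindent{\bf #1}}

\title{Algebraicity of Tate-linear hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in odd characteristic every subvariety of a central leaf of $\calA_g$ lies in an algebraic Tate-linear subvariety with the same monodromy, and that this monodromy has a rational structure independent of $\ell$. There is no restriction on the Newton polygon. On the ordinary locus this gives Chai's Tate-linear conjecture and Jiang's Mumford--Tate conjecture. The proof combines a rationality theorem for arbitrary compatible systems with an algebraization theorem for Hecke orbits.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an odd prime $p$ and put $k=\overline{\F}_p$. Over $\C$, every irreducible subvariety of $\calA_g$ lies in a totally geodesic algebraic subvariety with the same connected monodromy group, and this group is defined over $\Q$. Both facts rest on the Betti local system. The purpose of this paper is to prove their counterparts over $k$, for every Newton polygon.

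Over $k$ the role of totally geodesic subvarieties is played by Tate-linear ones. At an ordinary point these are the formal subtori of the Serre--Tate torus, studied in mixed characteristic by Noot and Moonen \cite{No,Mo}. Chai and Oort extended the notion to any central leaf $C$ \cite{Ch24}. In the formalism of D'Addezio--van Hoften \cite{DvH}, a Tate-linear formal subvariety $V(\fb)\subseteq C^{/x}$ is attached to a Dieudonn\'e--Lie algebra $\fb$, which also defines a unipotent group $U(\fb)$. Write $G(\mathcal M_S)$ for the monodromy group of the universal isocrystal on a smooth formal subvariety $S$. Grammatica showed that $G(\mathcal M_{V(\fb)})=U(\fb)$, and that $G(\mathcal M_S)\subseteq U(\fb)$ implies $S\subseteq V(\fb)$ \cite[1.1, 1.2]{Gr}.

A smooth subvariety $Z\subseteq C$ therefore has a formal Tate-linear hull at each point. Its dimension is usually much larger than that of $Z$. Our main theorem says that it is algebraic.

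\begin{thm}[Theorem \ref{hull}]\label{introhull}
Let $Z$ be a smooth, connected, locally closed subvariety of a central leaf $C\subseteq\calA_g$. There is an irreducible closed subvariety $Y\subseteq C$ containing $Z$ such that:
\begin{enumerate}
\item every formal branch of $Y$ is Tate-linear;
\item $Z$ and the normalization of $Y$ have the same connected monodromy groups, both $\ell$-adic and overconvergent;
\item if $x\in Z(k)$ and $G(\mathcal M_{Z^{/x}})=U(\fb)$, then $V(\fb)$ is a formal branch of $Y$ at $x$.
\end{enumerate}
\end{thm}

The second theorem supplies the analogue of the Mumford--Tate group. We show in Section \ref{secmot} that Andr\'e's motives of abelian varieties over $k$ form a $\Q$-linear category, whose Hom spaces are $\Q$-forms of the spaces of Tate classes.

\begin{thm}[Theorems \ref{rational} and \ref{bounded}, Proposition \ref{orbit}]\label{introrat}
Let $\calA$ be an abelian scheme over a smooth connected $k$-variety $Z$ and let $x\in Z(k)$. The Lie algebras of its $\ell$-adic monodromy groups, for $\ell\ne p$, are the realizations of one submotive of $\End(h_1(\calA_x))$. Conversely, the Hecke orbit of a point under a motivic subgroup $H$ (Definition \ref{defbounded}) lies in a family of finite type with monodromy in $H$. The variety $Y$ above is a component of the closure of such an orbit.
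\end{thm}

If $\calA_x$ is supersingular, the first assertion is the $\ell$-adic part of a conjecture of Jiang--Shankar \cite[1.9]{JS}. On the ordinary locus we obtain the following.

\begin{cor}[Corollary \ref{ordinary}]
If $C$ is the ordinary locus, then $Y$ is a component of the ordinary locus of the reduction of a special subvariety. The generic Mumford--Tate group of this special subvariety is a $\Q$-form of the connected arithmetic $\ell$-adic monodromy group of $Z$, for every $\ell\ne p$.
\end{cor}

This is Jiang's Mumford--Tate conjecture \cite[1.2]{Ji2}. For Tate-linear $Z$ it is Chai's conjecture \cite[\S7]{Ch03}. Jiang proved both for products of GSpin Shimura varieties and in further cases, and reduced them in general to the Tate conjecture over function fields \cite{Ji1,Ji2}. Beyond the ordinary locus, Broe--Jiang determined the monodromy of fourfolds not of Mumford type by lifting to characteristic zero \cite{BJ}. Lifting cannot work in general: examples of B\"ultel and Katz have non-minuscule or exceptional monodromy (see \cite{Bu} and \cite[\S1.1]{BJ}). Theorem \ref{introhull} applies to these examples as well. We do not treat $p=2$.

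\unit{An idea of the proof.} Rationality is reduced to a statement about angles between monodromy-invariant lines. We show that the ring $R$ generated by their cosines has the following property: every element close to $1$ is a positive rational number times a square \emph{of $R$}. The square root is built from Pfaffians of Frobenius. This is suggested by the Artin--Tate formula, in which a special value of an $L$-function determines a discriminant up to squares. The property lets us halve angles indefinitely, and the $2$-adic component then forces $R=\Q$.

A Hecke orbit under $H$ is finite when Frobenius is central in $H$. We show that boundedness of orbits propagates along any subvariety with monodromy in $H$, by a count of modular forms modelled on Napier--Ramachandran's proof of Nori's Lefschetz theorem \cite{NR}. We then reach a point with central Frobenius through a chain of curves attached to roots of $H$. These curves come from Chai's Hilbert trick \cite{Ch95} and from B\"ultel's idea of tensoring different lifts of one abelian variety \cite{Bu}.

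\unit{Organization of the paper.} Section \ref{sechol} concerns arbitrary compatible systems and proves $R=\Q$. Section \ref{secmot} deduces the rationality of monodromy. Section \ref{sechecke} studies Hecke orbits and constructs the hull.

\unit{Notation and conventions.} (1) Varieties are quasi-projective over $k$. We descend them to finite fields $\F_q$ and enlarge $q$ freely. Monodromy, invariants and irreducibility are geometric unless stated otherwise, and irreducible means absolutely irreducible.

(2) The letter $\ell$ denotes a prime different from $p$, and $\A\subseteq\prod_\ell\Ql$ is the restricted product.

(3) We assume $g\ge2$. The auxiliary level structure on $\calA_g$ only contributes finite covers and is suppressed.

\section{Holonomy of compatible systems}\label{sechol}

Abelian varieties play no role in this section. We define the ring $R$, produce square roots in it from a family of double covers, and conclude by a descent at the prime $2$.

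\subsection{Systems, threads and holonomies}

\begin{deffa}
A \emph{system} on a smooth connected variety $S$ is a family $\calV=(\calV_\ell)_\ell$ of lisse $\Ql$-sheaves on a model of $S$ over $\F_q$. They are required to be pure of weight $0$, to carry perfect symmetric pairings, and to have rational Frobenius polynomials independent of $\ell$.

A \emph{thread} is a morphism $B\to S$, with $B$ smooth and connected, along which the invariants of $\calV_\ell$ form a line $\Ql t$. If $b,b'\in B(k)$ have the same image, their \emph{holonomy} is
\[\ip{t(b)}{t(b')}/\ip tt\in\textstyle\prod_\ell\Ql.\]
Let $R$ be the $\Q$-span of all holonomies.
\end{deffa}

By \cite{De80} a system is geometrically semisimple and the rank of its invariants is independent of $\ell$. In particular the pairing is nondegenerate on invariants, so $\ip tt\ne0$. External products show that $R$ is a ring.

\begin{thm}\label{holonomy}
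We have $R=\Q$.
\end{thm}

\unit{Contractions.} Let $\calG$ be a system on $S$. A \emph{tensor thread} is a morphism $f:B\to S^n$, with $B$ smooth and connected, together with a subgroup $\Gamma\subseteq\mathfrak S_n$ fixing $f$. We require that the invariants of $f^*\calG^{\boxtimes n}$ on which $\Gamma$ acts by the sign form a line $\Ql t$.

\begin{lem}\label{contract}
Take finitely many tensor threads, with points $b_i,b_i'$. In the tensor $\bigotimes_i t_i(b_i)\otimes t_i(b_i')/\ip{t_i}{t_i}$, contract all factors in pairs, each pair lying over one point of $S$. The result belongs to $R$ if every pair joins a primed and an unprimed factor. If $\calG$ is irreducible, it belongs to $R$ in any case.
\end{lem}
\begin{proof}
In the first case, taking the product of the threads reduces us to $\ip{\sigma t(b)}{t(b')}/\ip tt$, where $\sigma\in\mathfrak S_n$ and $\sigma f(b)=f(b')$. Let $\Omega$ be a smooth connected variety with a free action of $\mathfrak S_n$. Descend $\calG^{\boxtimes n}$, twisted by the sign, to $(S^n\times\Omega)/\mathfrak S_n$. Then $(B\times\Omega)/\Gamma$ is a thread, and up to sign our number is the holonomy of $(b,u)$ and $(b',\sigma u)$.

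In general there are as many primed--primed pairs as unprimed--unprimed pairs. For irreducible $\calG$ the diagonal $S\to S^2$ is a tensor thread whose invariant is dual to the pairing. Inserting it removes one pair of each kind and divides the result by the rank.
\end{proof}

\begin{lem}\label{sqrt}
Let $\calG$ be an irreducible system of rank $2m+1\ge5$ on $S$. Let $T,T'\subseteq S$ be threads through a point $\tau_0$, with invariants $\delta,\delta'$. Suppose that their monodromy groups contain $\SO(\delta^\perp)$ and $\SO(\delta'^\perp)$ for all $\ell$. Then
\[c=\frac{\ip{\delta(\tau_0)}{\delta'(\tau_0)}^2}{\ip\delta\delta\ip{\delta'}{\delta'}}\]
belongs to $\A$, and $c=ds^2$ with $d\in\Q_{>0}$ and $s\in R$.
\end{lem}
\begin{proof}
After an \'etale double cover of $S$ we may assume that $\det\calG$ is trivial. By Chebotarev's theorem, $T$ has a closed point $\tau$ whose Frobenius $F$ fixes $\delta$, has no eigenvalue $\pm1$ on $\delta^\perp$, and has nonzero trace. These conditions can be read off the characteristic polynomial, so they hold for all $\ell$. Choose $\tau'$ and $F'$ on $T'$ likewise.

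The projector onto $\delta$ is a rational polynomial in a conjugate of $F$, the polynomial being independent of $\ell$, and similarly for $\delta'$. The number $c$ is the trace of the product of the two projectors. Since arithmetic monodromy preserves a lattice, $c\in\A$.

Let $\omega\in\calG^{\otimes2m}$ be an alternating tensor spanning $\det(\delta^\perp)$. It is the invariant of the tensor thread $T\to S^{2m}$ with $\Gamma=\mathfrak S_{2m}$. Define $\omega'$ similarly. The graph of Frobenius in $S^2$ is also a tensor thread. Its invariant at $\tau$ is $F$, viewed as a $2$-tensor, and contracting $F$ with itself gives $\Tr F\in\Q^\times$. By Lemma \ref{contract},
\[s=\frac{\ip{F^{\otimes m}}{\omega(\tau)}\,\ip{\omega(\tau_0)}{\omega'(\tau_0)}\,\ip{\omega'(\tau')}{F'^{\otimes m}}}{\ip\omega\omega\ip{\omega'}{\omega'}}\in R.\]
The first factor is a multiple of the Pfaffian of $F-F^{-1}$. Precisely,
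\[\frac{\ip{F^{\otimes m}}{\omega(\tau)}^2}{\ip\omega\omega}=\frac{(m!)^2}{(2m)!}\det\big(F-F^{-1}\mid\delta^\perp\big).\]
This is rational and independent of $\ell$. It is positive because the eigenvalues of $F$ have absolute value $1$. Finally $\ip{\omega(\tau_0)}{\omega'(\tau_0)}^2=c\,\ip\omega\omega\ip{\omega'}{\omega'}$, so $s^2$ is a positive rational multiple of $c$.
\end{proof}

\subsection{A family of double covers}

Call a holonomy \emph{standard} if it arises as follows. The variety $S$ is the complement of a smooth divisor $D$ in a smooth variety $\bar S$, and $\calV$ is tame along $D$. The thread is $\psi^{-1}(S)$ for a map $\psi:\PP^1\to\bar S$ transversal to $D$, and $(b,b')=(0,\infty)$. The next lemma is proved at the end of the section.

\begin{lem}\label{standard}
The standard holonomies span $R$.
\end{lem}

For a polynomial $P$, let $|P|$ be the sum of the absolute values of its coefficients. The point of the next statement is that $\varepsilon$ does not depend on $\deg P$.

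\begin{prop}\label{uniform}
Let $x=(x_1,\dots,x_r)$ be standard holonomies. There is $\varepsilon>0$ with the following property. For every $P\in\Q[X_1,\dots,X_r]$ with $|P|\le\varepsilon$, the element $1+P(x)$ is invertible in $\prod\Ql$, and its inverse lies in $\A$ and equals $ds^2$ with $d\in\Q_{>0}$, $s\in R$.
\end{prop}
\begin{proof}
Let $(\bar S_i,D_i,\calV_i,\psi_i)$ define $x_i$. Let $c$ be a large constant depending only on these data. If $\varepsilon$ is small, we can write
\begin{equation}\label{shape}
P(x)=\frac{-2}{3n+2N+1}\sum_{e=1}^N\epsilon_e\mu_e,\qquad n\ge c(N+1),
\end{equation}
with signs $\epsilon_e$ and monomials $\mu_e$ in $x$. Indeed, take a large and divisible even denominator, then add at most two cancelling pairs of terms to satisfy the congruence modulo $3$.

\unit{Step 1: a nodal curve.} Take a rational nodal plane curve with at least $N$ nodes and blow up the surplus ones. This gives a curve $\Theta_0$ with $N$ nodes and $\Theta_0^2>0$. Blow up a general point of $\Theta_0$, with exceptional curve $\Theta_1$, then a general point of $\Theta_1$, with exceptional curve $\Theta_2$. Put $\Theta=\Theta_0+\Theta_1+\Theta_2$. After blowing up further general points of $\Theta$ and taking strict transforms, we have a surface $X$ on which $\Theta\cdot\Theta_i=-n$ for each $i$.

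Identify the normalizations of the $\Theta_i$ with one $\PP^1$, so that the points where two components meet correspond. Let $z_e,z_e'\in\PP^1$ lie over the $e$-th node of $\Theta_0$. For each occurrence $\sigma$ of a variable $x_i$ in a monomial $\mu_e$, let $\phi_\sigma:\PP^1\to\PP^1$ be a general map of degree $2N+2$ sending $z_e'$ to $\infty$ and the other $2N-1$ marked points to $0$. The fibre of $\phi_\sigma$ over any given point of $k^\times$ is a general divisor. So the maps $\psi_i\phi_\sigma$ define morphisms $\Theta\to\bar S_i$ transversal to $D_i$, and the preimages of these divisors are pairwise disjoint and avoid the singularities of $\Theta$.

Let $\calV$ be the tensor product of the pullbacks of the $\calV_i$. Since $\phi_\sigma$ is unramified over $\psi_i^{-1}(D_i)$ and $\PP^1$ is simply connected, pulling back by $\phi_\sigma$ does not change the monodromy group. The monodromy on $\PP^1$ is generated by inertia groups, each of which acts on only one tensor factor. Hence $\calV$ has a line $\Ql t$ of invariants on each normalized component, and its holonomy at the $e$-th node is $\mu_e$.

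\unit{Step 2: extension to a surface.} The obstructions to extending $\Theta\to\bar S_i$ to the formal neighbourhood of $\Theta$ lie in the groups $H^1(\Theta,T_{\bar S_i}\otimes\calO(-j\Theta))$ for $j\ge1$. On each normalized component, $T_{\bar S_i}$ is a sum of line bundles of degree at least $-c_0(2N+2)$, with $c_0$ depending only on the $\psi_i$. Each component has at most $2N+2$ points over nodes. So these groups vanish if $c$ is large, and so do the groups $H^1(\Theta,\calO(-j\Theta))$. This condition does not involve the number of indices $\sigma$.

The curve $\Theta$ is negative definite, so over $k$ there is a contraction $X\to\bar X$ to a normal projective surface \cite[2.9]{Ar62}. By Grothendieck's existence theorem and Artin approximation, the maps $\Theta\to\bar S_i$ extend over an \'etale neighbourhood of the singular point. Compactify this neighbourhood, resolve it away from that point, and keep the notation $X\to\bar X$. Now $\calV$ is a system on a dense open subset of $X$. Near $\Theta$ it is tamely ramified along a smooth divisor transversal to $\Theta$.

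Exactly one irreducible summand of $\calV_\ell$ has invariants along the normalization of $\Theta_0$. It is defined over $\Ql$, self-dual and Frobenius-stable, and it contains $t$ on all three components. By \cite{Dr}, its companions are summands of the other $\calV_{\ell'}$ with the same property. These summands therefore form a system, and we may assume that $\calV$ is irreducible. Rescale its pairing so that $\ip tt=1$.

\unit{Step 3: the double covers.} Let $M$ be the pullback of a sufficiently ample line bundle on $\bar X$, twisted by $\calO(-\Theta)$, and put $L=M^2$. By the vanishing in Step 2, the theorem on formal functions and Serre vanishing, the restriction $H^0(X,L)\to H^0(\Theta,L)$ is onto and $L(-\Theta)$ is globally generated. We may also assume that the sections of $L(-\Theta)$ separate first-order jets at any eight points outside $\Theta$.

Choose a section $\gamma$ of $M$ on the normalization of $\Theta$, with simple zeros in general position. We require that its values agree where two components meet, and that $\gamma(z_e')=\epsilon_e\gamma(z_e)$. For $I\subseteq\{0,1,2\}$, let $A_I$ be the affine space of those $f\in H^0(X,L)$ which equal $\gamma^2$ on $\Theta_i$ for all $i\in I$.

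Let $\calK_\ell$ be the intersection complex of $\calV_\ell$, placed generically in degree $0$. Its trace function $\calK(y)$ is rational and independent of $\ell$ \cite{Fu}, and its singular support has dimension $2$ \cite{Be}. Let $S_\ell\subseteq A_\emptyset$ be the open set where $\{f=0\}$ is smooth and transversal to this singular support. It meets $A_{012}$. Indeed, outside $\Theta$ this is a dimension count, and at the zeros of $\gamma$ the complex $\calK_\ell$ is lisse and the normal derivative of $f$ is arbitrary.

For $f\in S_\ell$, the double cover $X_f=\{y^2=f\}\to X$ is transversal to the singular support. So the pullback of $\calK_\ell$ is locally acyclic over $S_\ell$ and self-dual on each fibre \cite{Be,Sa}. The anti-invariant parts of $H^j(X_f,\calK_\ell)$ thus form lisse sheaves $\calG^j_\ell$, pure of weight $j$ and satisfying Poincar\'e duality. Put $\calG_\ell=\calG^2_\ell(1)$.

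Over $A_I$, the normalization of $\Theta_i$ has two lifts $\Theta_i^\pm=\{y=\pm\gamma\}$ for $i\in I$. They give invariant sections $\delta_i=t[\Theta_i^+]-t[\Theta_i^-]$ of $\calG_\ell$. We compute their products over $A_{012}$. The boundary contributes nothing, by tameness and transversality. On $X$ we have $(t[\Theta_0])^2=\Theta_0^2-2N+2\sum\mu_e$, where $\Theta_0^2=-n-1$. The two lifts meet over the $n$ zeros of $\gamma$ and twice over each node with $\epsilon_e=-1$. Hence $t[\Theta_0^+]\cdot t[\Theta_0^-]=n+2\sum_{\epsilon_e=-1}\mu_e$, and \eqref{shape} gives
\begin{equation}\label{gram}
\delta_0^2=2(t[\Theta_0])^2-4\,t[\Theta_0^+]\cdot t[\Theta_0^-]=-2(3n+2N+1)\big(1+P(x)\big).
\end{equation}
In the same way
\[\delta_1^2=-6n-4,\quad\delta_2^2=-6n-2,\quad\delta_0\delta_1=\delta_1\delta_2=2,\quad\delta_0\delta_2=0.\]
In particular any two of the $\delta_i$ are linearly independent.

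\unit{Step 4: monodromy.} We use Katz's method of moments \cite{Ka}. Let $|I|\le2$, and let $\chi$ be the quadratic character of a large field $\F_Q$. The alternating sum of the Frobenius traces on the $\calG_\ell^j$ at $f$ is $\sum_{y\in X(\F_Q)}\calK(y)\chi(f(y))$.

Let $f$ be uniform in $A_I(\F_Q)$. For $y\notin\Theta$, any eight of the variables $\chi(f(y))$ are independent and symmetric. By irreducibility $\sum\calK(y)^2\sim Q^2$. So for $j\le4$ the $2j$-th moment of $Q^{-1}\sum_{y\notin\Theta}\calK(y)\chi(f(y))$ tends to $(2j-1)!!$.

The sum over $\Theta_i$ is $Q+O(\sqrt Q)$ if $i\in I$. If $i\notin I$, a general $f$ has a simple zero on $\Theta_i$ at which $\calV$ is lisse. The sum is then $O(\sqrt Q)$ outside a set of density $O(1/Q)$, on which it is $O(Q)$.

The total sum thus has mean square $O(Q^2)$. By Deligne's equidistribution theorem $\calG^j_\ell=0$ for $j>2$, and by duality also for $j<2$. Moreover, the quotient $\calG_I=\calG_\ell/\langle\delta_i:i\in I\rangle$ on $A_I\cap S_\ell$ has at most $1$ invariant in $\calG_I\otimes\calG_I^\vee$ and at most $105$ in its eighth tensor power. The rank of $\calG_\ell$ is
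\[\chi(X,\calK_\ell)-\chi(\{f=0\},\calK_\ell)\ \ge\ \chi(X,\calK_\ell)+\operatorname{rk}\calV\cdot L(L+K_X),\]
which is at least $7$ for our choice of $M$.

So $\calG_I$ is irreducible of rank at least $5$. The $\delta_i$ with $i\in I$ therefore span all the invariants, and $\calG_I$ is their orthogonal complement. Guralnick and Tiep proved that a reductive subgroup of $\mathrm O_d$, $d\ge5$, with the same eighth moment as $\mathrm O_d$ contains $\SO_d$ \cite[1.4]{GT}. Hence the monodromy group of $\calG_I$ contains $\SO(\calG_I)$.

\unit{Step 5: conclusion.} The sheaves $\calG_\ell$ are compatible and irreducible. By \cite{Dr} they all extend to $S=S_2$, the open set for $\ell=2$, and they form a system $\calG$ there. Put $T_I=A_I\cap S$. Taking $I=\{0\}$ shows that $\delta_0^2$ is invertible.

If $\calG$ has odd rank, apply Lemma \ref{sqrt} to the threads $T_0,T_1$ at a point of $T_{012}$. If it has even rank, apply it to the system $\delta_2^\perp$ on $T_2$ and the threads $T_{02},T_{12}$. In both cases the squared cosine is a positive rational multiple of $(1+P(x))^{-1}$, by \eqref{gram}.
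\end{proof}

\subsection{Halving angles}

\begin{proof}[Proof of Theorem \ref{holonomy}]
For $r\in R$, let $\|r\|$ be the infimum of $|P|$ over all expressions $r=P(x)$ in standard holonomies. This is a submultiplicative seminorm. Let $\mathcal C$ be the group $\Q_{>0}\cdot(R^\times)^2$. We claim that
\begin{equation}\label{ball}
\|r\|<1\ \Longrightarrow\ 1+r\in\mathcal C.
\end{equation}
Write $r=P(x)$ with $|P|<1$. For rational $u\in[0,1]$, let $B$ be a long truncation of $\sum(-uP)^j$, so that $|B|\le1/(1-|P|)$. If $u'$ is close enough to $u$, uniformly in $u$, then $B(1+uP)$ and $B(1+u'P)$ are both within $\varepsilon$ of $1$. By Proposition \ref{uniform} their values lie in $\mathcal C$, hence so does $(1+u'r)/(1+ur)$. Going from $u=0$ to $u=1$ proves \eqref{ball}.

Let $K\subseteq\C$ be an imaginary quadratic field in which $p$ is inert. Define the seminorm on $R_K=R\otimes K$ in the same way. Its completion $\widehat R$ is a commutative complex Banach algebra with a conjugation. Let $\mathcal U$ be the set of $z\in R_K$ with $z\bar z=1$ whose image in $\widehat R$ is $e^{ia}$ for some $a=\bar a$. We show that every $z\in\mathcal U$ can be written
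\begin{equation}\label{halve}
z=uz_1^2,\qquad u\in K,\quad u\bar u=1,\quad z_1\in\mathcal U.
\end{equation}
Choose $b\in R_K$ close to $e^{ia/2}$ and put $w=b+z\bar b$. Then $w=z\bar w$, and $w=e^{ia/2}\rho$ with $\rho=\bar\rho$ close to $2$. By \eqref{ball}, $w\bar w=ds^2$ with $d\in\Q_{>0}$ and $s\in R^\times$. The number $d$ is a local norm from $K$ at every place except possibly $p$. By reciprocity and Hasse's norm theorem, $d=c\bar c$ with $c\in K$.

Put $z_1=w/(cs)$. Then $z_1\bar z_1=1$ and $z=(c/\bar c)z_1^2$. In $\widehat R$ the element $\eta=\rho/(\sqrt d\,s)$ is self-conjugate with square $1$, so $\eta=e^{i\pi(1-\eta)/2}$. Thus $z_1=e^{ia/2}\eta\sqrt d/c$ lies in $\mathcal U$, which proves \eqref{halve}.

Now let $r\in R\cap\A$, and let $\theta\in K$ be small, nonzero and purely imaginary. Then $z=(1+\theta r)/(1-\theta r)$ lies in $\mathcal U$. It is a unit at almost all places, because $(1-\theta^2r^2)^{-1}\in\A$ by Proposition \ref{uniform}. If $h$ is the class number of $K$, there is $u\in K$ of norm $1$ such that $z^h/u$ is a unit everywhere.

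Iterating \eqref{halve} gives $z=u_jz_j^{2^j}$ for every $j$. The ideal of $u_j^h/u$ is a $2^j$-th power, its valuation at $p$ being zero. Hence $(z^h/u)^{12h}$ is a $2^j$-th power for every $j$, and its $2$-adic component is a root of unity. In particular the component $r_2\in\Q_2$ is algebraic.

Suppose that $r_2=0$. Then $u$ is a root of unity, so $z$ is a unit everywhere, for every choice of $K$ and $\theta$. If $r_\ell\ne0$, we could choose $K$ split at $\ell$ and $\theta$ with $\theta r_\ell$ close to $1$ at one place over $\ell$, a contradiction. So $R\cap\A$ embeds in $\Q_2$ and is an algebraic extension of $\Q$. It maps to $\Ql$ for every $\ell$, so it equals $\Q$ by Chebotarev's theorem. Finally, for any $r\in R$ and small rational $u\ne0$ we have $(1+ur)^{-1}\in R\cap\A=\Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{standard}]
Let $x$ be the holonomy of $(S,\calV,B,b,b')$, with $b\ne b'$. Let $S'\to S$ be a Galois \'etale cover, with group $\Gamma$, on which $\calV_2$ has pro-$2$ monodromy. Let $\Omega$ be a smooth connected \emph{projective} variety with a free action of $\Gamma$ (Godeaux--Serre). Pulling everything back to $(S'\times\Omega)/\Gamma$ does not change $x$. The $\Gamma$-torsor now comes from the proper variety $\Omega/\Gamma$, so $\calV_2$ is tame on every curve. Comparing Euler characteristics, so is every $\calV_\ell$. By \cite{KS}, all pullbacks of $\calV$ are then tame along all boundary divisors. By Bertini's theorem we may also assume that $B$ is an affine curve, with smooth completion $\bar B$.

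Over $k$ there is $n>0$ with $nb\sim nb'$. Let $A$ be a general effective divisor of large degree, and let $s_0,s_\infty$ be sections of one line bundle with divisors $nb+A$ and $nb'+A$. For $e\gg0$, take a general curve
\[\Big\{s_0+\sum_{0<i<e}\tau^is_i+\tau^es_\infty=0\Big\}\subseteq\bar B\times\PP^1\]
among those of multiplicity $n$ at $(b,0)$ and $(b',\infty)$. Let $h:\bar B_1\to\PP^1$ be the projection from its normalization, and let $B_1$ be the preimage of $B$. By Bertini's theorem $B_1$ is again a thread. The two multiple points are ordinary and $h$ is \'etale over $0$ and $\infty$. A dimension count shows that $h$ is simply branched, that it is \'etale on $\bar B_1\setminus B_1$, and that each fibre contains at most one point which is ramified or outside $B_1$.

Glue $h^{-1}(0)$ to $h^{-1}(\infty)$, matching the two points over each point of $A$, and the $n$ points over $b$ with those over $b'$. The resulting nodal curve maps to $S$. Embed it in the product of $S$ with an affine space. It then lies on a smooth surface \cite{AK}. Compactify the latter to a smooth projective surface $X$ whose boundary is transversal to $\bar B_1$.

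The fibres of $h$ define a map $\psi:\PP^1\to\operatorname{Hilb}^{\deg h}(X)$ with $\psi(0)=\psi(\infty)$. On the locus of reduced subschemes $\xi$ missing the boundary, consider the system $\bigoplus_{y\in\xi}\calV_y$. Near $\psi(\PP^1)$, the complement of this locus is a smooth divisor transversal to $\psi$, along which the system is tame. We obtain the standard holonomy $(nx+\deg A)/(n+\deg A)$. Since $1$ is standard, this proves the lemma.
\end{proof}

\section{Motivated classes and monodromy}\label{secmot}

We now pass from invariant lines to arbitrary invariants of geometric families. Recall that the \emph{motivated classes} on a smooth projective $X$ are spanned over $\Q$ by the classes $\mathrm{pr}_{X*}(\alpha\cup*\beta)$, where $\alpha,\beta$ are algebraic on some $X\times X'$ and $*$ is a Lefschetz involution. They are stable under cup products and correspondences, and they include the K\"unneth projectors and the Lefschetz $\fsl_2$ \cite[\S\S1--2]{An96}. We consider them in all $\ell$-adic cohomologies at once.

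\begin{prop}\label{numbers}
Intersection numbers of motivated classes are rational and independent of $\ell$.
\end{prop}
\begin{proof}
We must treat $\ip\alpha{L^{-j}\beta}$ for algebraic $\alpha,\beta$ and ample $L$. Up to sign this is $\ip\alpha{(L+h)^{-1}\beta}$ on $X\times\PP^{j-1}$, where $h$ is the hyperplane class. So we may assume that $j=1$, that $\dim X=2m+1\ge3$, and that $\alpha=\beta$ has dimension $m$. By \cite[5.8]{Kl}, a nonzero multiple of $\alpha$ plus a multiple of $L^{m+1}$ is the class of a smooth subvariety, with components $W_1,\dots,W_r$. Let $W_0$ be a general complete intersection of dimension $m$, so that all the $W_i$ are disjoint.

For $d\gg0$ there is a smooth $X'\in|dL|$ containing all the $W_i$ \cite{AK}. The vanishing cohomology of the smooth members of $|dL|$, twisted by $m$, is a system. Let $t_i$ be the projection of $[W_i]$ to it. Then
\begin{equation}\label{van}
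\ip{t_i}{t_j}=(W_i\cdot W_j)_{X'}-d^{-1}\ip{W_i}{L^{-1}W_j}.
\end{equation}
In particular $\ip{t_0}{t_0}\in\Q$, and $\ip{t_0}{t_i}\in\Q^\times$ for $i>0$.

The members containing $W_i$ form a very ample linear system on the blow-up of $X$ along $W_i$. By the global invariant cycle theorem, their invariants in $H^{2m}(X')$ are spanned by $H^{2m}(X)$ and $[W_i]$. So these members form a thread with invariant $t_i$. By Lemma \ref{contract} and Theorem \ref{holonomy}, the numbers
\[\frac{\ip{t_0}{t_i}^2}{\ip{t_0}{t_0}\ip{t_i}{t_i}},\qquad\frac{\ip{t_0}{t_i}\ip{t_i}{t_j}\ip{t_j}{t_0}}{\ip{t_0}{t_0}\ip{t_i}{t_i}\ip{t_j}{t_j}}\]
are rational. Hence so are all the $\ip{t_i}{t_j}$, and \eqref{van} finishes the proof.
\end{proof}

The following form of Andr\'e's deformation principle does not assume that motives are semisimple.

\begin{prop}\label{transport}
Let $\mathcal X\to B$ be smooth and projective, with $B$ smooth and connected, and let $b,b'\in B(k)$. The projection of $H^*(\mathcal X_b)$ onto the monodromy invariants, followed by parallel transport to $b'$, is motivated. For any two primes $\ell$, it is induced by the same motivated correspondence.
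\end{prop}
\begin{proof}
By Bertini's theorem we may assume that $B$ is a curve. Choose a smooth projective $W\to\bar B$ whose restriction to $B$ is an alteration $\pi$ of $\mathcal X$. The maps
\[u_b=i_b^*\pi_*:H^*(W)\to H^*(\mathcal X_b),\qquad v_b=\pi^*i_{b*}:H^*(\mathcal X_b)\to H^*(W)\]
are algebraic and mutually adjoint. Let $f$ be multiplication by the class of a fibre of $W$.

The map $v_b$ factors through the coinvariants. An invariant class $\xi$ lifts to a class of pure weight on $\mathcal X$, whose pullback extends to a class $y$ on $W$. Then $v_b\xi=fy$ and $u_{b'}y=\deg\pi\cdot\xi(b')$. By adjointness $u_{b'}$ kills $\ker f$. So the desired map is $(\deg\pi)^{-1}u_{b'}f^+v_b$, for any $f^+$ with $ff^+f=f$. It remains to find a motivated $f^+$.

Let $L$ be ample on $W$. For $a\in\Q_{>0}$, let $w_a$ be the Weyl element of the $\fsl_2$ attached to $L+af$, and put $f^\dagger=w_a^{-1}fw_a$. The decomposition theorem \cite{BBD} writes $H^*(W)=\bigoplus H^j(\bar B,{}^p\mathcal H^i)$, with $f$ raising $j$ by $2$. Rescale the summands by $a^{-j/2}$. As $a^{-1/2}$ specializes to $0$, the operator $L+af$ specializes to $L_0+f$, where $L_0$ is the relative Lefschetz operator. By the absolute and relative hard Lefschetz theorems, $L_0$ and $f$ generate commuting copies of $\fsl_2$. At this specialization, $ff^\dagger$ is therefore invertible on the image of $f$.

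The same then holds for all but finitely many $a$. By Proposition \ref{numbers}, the characteristic polynomial of $ff^\dagger$ is rational and independent of $\ell$. So we can take $f^+=f^\dagger Q(ff^\dagger)$ for a suitable $Q\in\Q[T]$.
\end{proof}

\unit{Motives of abelian varieties.} A \emph{Tate class} is a class fixed by a power of Frobenius. Andr\'e proved that the reduction of a Hodge class on a CM abelian variety is motivated, and that motivated classes span the Tate classes of every abelian variety over $k$ \cite{An06}. (By \cite{OAI} one can replace ``motivated'' by ``algebraic'', but we do not need this.)

The Poincar\'e pairing on the Tate classes of an abelian variety is perfect. So Proposition \ref{numbers} shows that the motivated classes are a $\Q$-form of the Tate classes, for every $\ell$. From now on a \emph{motive} is an object of the tensor category generated by the $h_1(A)$, with motivated morphisms. This category is semisimple, and a motive is determined by the germ of its Frobenius. By Tate's theorem $\End(h_1(A))$ has $\End^0(A)$ as its space of motivated classes. We normalize weights and slopes so that $h_1(A)$ has weight $1$ and slopes in $[0,1]$.

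\begin{thm}\label{rational}
Let $\calA$ be an abelian scheme over a smooth connected variety $Z$, and let $x\in Z(k)$.
\begin{enumerate}
\item A horizontal tensor which is motivated at $x$ is motivated at every point, and such tensors span the horizontal Tate classes.
\item The Lie algebras of the geometric and arithmetic $\ell$-adic monodromy groups are the realizations of submotives of $\End(h_1(\calA_x))$ which do not depend on $\ell$.
\end{enumerate}
\end{thm}
\begin{proof}
Apply Proposition \ref{transport} to the powers of $\calA$. This gives (1), and shows that the geometric invariants in each tensor space form a submotive independent of $\ell$. Both groups are reductive \cite{De80,Za}. Their Lie algebras are therefore the annihilators of these submotives and of the horizontal motivated classes respectively.
\end{proof}

By Zarhin's theorem \cite{Za}, a horizontal motivated map $h_1(\calA)\to h_1(\calA')$ is a rational multiple of a homomorphism of abelian schemes.

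\section{Hecke orbits and Tate-linearity}\label{sechecke}

We now prove that a rational structure on a group is enough to make its Hecke orbits algebraic, and we deduce the main theorem. The prime $\ell$ is fixed until Subsection \ref{sechull}.

\subsection{Bounded orbits}

Let $(A,\lambda)$ be a polarized abelian variety over $k$, and put $V=V_\ell A$. Let $\varpi=\pi^2/q\in\Sp(V)$, where $\pi$ is the Frobenius endomorphism over $\F_q$. For $h\in\Sp(V)$, the lattice $hT_\ell A$ defines a polarized abelian variety $A_h$ with a frame $h:V\to V_\ell A_h$.

\begin{deffa}\label{defbounded}
A connected reductive subgroup $H\subseteq\Sp(V)$ is \emph{motivic} if it contains a power of $\varpi$ and its Lie algebra $\fh$ is a submotive of $\End(h_1(A))$.

The pair $(A,H)$ is \emph{bounded} if there are a compact open subgroup $H_0\subseteq H(\Ql)$ and a polarized abelian scheme over a $k$-scheme of finite type, equipped with an $H_0$-torsor of frames, in which every $(A_h,h)$ with $h\in H(\Ql)$ occurs.
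\end{deffa}

Passing to finite covers allows us to shrink $H_0$.

\begin{thm}\label{bounded}
If $H$ is motivic, then $(A,H)$ is bounded.
\end{thm}

\begin{lem}\label{serre}
Boundedness is invariant under isogeny. Suppose that a totally real field $F$ acts symmetrically on $A$ and that $H$ is a group over $F\otimes\Ql$. If the base change of $(A,H)$ to a totally real extension of $F$ is bounded, then so is $(A,H)$.
\end{lem}
\begin{proof}
In both cases we have a homomorphism $A\to A'$ with finite kernel, compatible with the polarizations up to a scalar. It induces homomorphisms $A_h\to A'_h$. Such homomorphisms into the fibres of a family bounding $(A',H')$ are parameterized by a scheme of finite type. On each connected component, the frames $h$ lie in a torsor under the stabilizer of $V$ in $H_0'$. This stabilizer has Lie algebra $\fh$, so a finite cover gives the required family.
\end{proof}

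Let $\calS_U$ be the moduli space of principally polarized abelian varieties with a small level $U\subseteq\Sp_{2g}(\Z_\ell)$. The group $\Sp_{2g}(\Ql)$ acts on $\widetilde\calS=\varprojlim\calS_U$ and on its Hodge line bundle $\omega$.

\begin{prop}\label{propagate}
Let $\calA$ be a principally polarized abelian scheme over a smooth connected variety $Z$, and let $z\in Z(k)$. Suppose that $(\calA_z,H)$ is bounded and that $H$ contains the connected monodromy group. Let $\widetilde Z$ be the component of the pullback of $\widetilde\calS$ through a frame $\tilde z$ at $z$. Let $X_U\subseteq\calS_U$ be the closure of the image of $\widetilde Z(k)H(\Ql)$. Then the system $(X_U)$ becomes constant as $U$ decreases to $H_0$. In particular $(\calA_{z'},H)$ is bounded for every $z'\in Z(k)$.
\end{prop}
\begin{proof}
We may assume that the monodromy lies in $H_0$. Fix $U_0\supseteq H_0$, and put $\calS=\calS_{U_0}$ and $n=\dim\calS$. We use the compactifications of \cite{FC}.

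\unit{A uniform weight.} There is a weight $w$ such that, for every $U\subseteq U_0$, the sections of $\omega^w$ on $\calS_U$ separate the points of each fibre of $\rho:\calS_U\to\calS$. We argue as in \cite{Ke}. Let $\calO(1)$ be a very ample power of $\omega$ on the minimal compactification, and let $\mathcal F$ be a coherent extension of $\rho_*\Omega^n$. By Serre vanishing, $(\mathrm{Fr}^e_*\mathcal F)(n+1)$ is $0$-regular for $e\gg0$, hence globally generated. Over $\calS$ the Cartier operator maps it onto $(\rho_*\Omega^n)(n+1)$. As $\Omega^n=\omega^{g+1}$, this gives $w$.

\unit{Finitely many conditions.} Let $\mathcal E$ be the space of forms of weight $w$ and of any level $U\supseteq H_0$. For every $j$, the forms vanishing to order $j$ at all points of $\tilde zH(\Ql)$ have finite codimension in $\mathcal E$. Indeed, we may take the base of the bounding family to be normal, with a normal projective compactification mapping to a toroidal compactification of $\calS$. The covers $\calS_U$ extend to Kummer \'etale covers of the latter. By Koecher's principle, the $j$-jets of all forms in $\mathcal E$ therefore give global sections of a single vector bundle, namely the pullback of the logarithmic principal parts of $\omega^w$.

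\unit{Vanishing along translates.} Let $\bar Z$ be a normal projective compactification of $Z$ mapping to the minimal compactification. There is $c$ such that nonzero sections of $\omega^m$ on $\bar Z$ vanish to order at most $cm$ at $z$. Take $j>cw$, and let $f\in\mathcal E$ vanish to order $j$ on $\tilde zH(\Ql)$. For $h\in H(\Ql)$, the translate of $f$ by $h$ restricts to a connected finite \'etale cover of $Z$, of some degree $e$. There it vanishes to order $j$ at every point over $z$. Its norm is a section of $\omega^{we}$ on $\bar Z$ vanishing to order $je$, hence zero. So $f$ vanishes on $\widetilde Z(k)H(\Ql)$.

The restrictions of $\mathcal E$ to this set thus form a finite-dimensional space, and they all come from one level $U_1$. For $H_0\subseteq U\subseteq U_1$, the choice of $w$ shows that $X_U\to X_{U_1}$ is injective on points. It is also finite, unramified and surjective, so it is an isomorphism of reduced schemes.
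\end{proof}

Over a curve, any polarized abelian scheme becomes isogenous to a principally polarized one after a finite cover. So the last assertion holds along curves for arbitrary polarizations.

\subsection{Moving along a root}

Let $F\ne\Q$ be totally real. A \emph{Hilbert family} is a polarized abelian scheme of relative dimension $[F:\Q]$, with real multiplication by $F$, over a smooth connected curve. The first lemma is due to Chai \cite{Ch95}, and we recall the argument.

\begin{lem}\label{hilbert}
Let $B$ be an abelian variety over $k$ of dimension $[F:\Q]$, with real multiplication by $F$. Up to isogeny it is a fibre of a Hilbert family which has a supersingular fibre and whose generic Newton polygon is that of $B$.
\end{lem}
\begin{proof}
In a Hilbert modular variety, consider the closure of the Newton stratum of $B$. The union of its components without supersingular points is stable under $\ell$-adic Hecke correspondences. Suppose that it is nonempty. Then it contains a non-ordinary point. Indeed, an ordinary component has dimension at least $2$ and finitely many cusps, so it contains a complete curve, on which the Hasse invariant has a zero.

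A minimal nonempty closed Hecke-stable set of such non-ordinary points is proper and lies in one Ekedahl--Oort stratum. These strata are quasi-affine \cite{Oo}, so the set is finite. The self-isogenies of its points are then cocompact in $\SL_2(F\otimes\Ql)$, so these points are supersingular, a contradiction.
\end{proof}

\begin{lem}\label{realize}
Let $\mathcal B\to Z$ be a Hilbert family, let $\calW=h_1(\mathcal B)$, and let $N$ be a motive with an action of $F$. Suppose that $\Sym^r_F\calW\otimes_FN$ has weight $1$ and generic slopes in $[0,1]$. After a finite cover of $Z$, it is isomorphic to $h_1$ of an abelian scheme, through a horizontal motivated isomorphism.
\end{lem}
\begin{proof}
Choose a Galois CM field $E\supseteq F$ containing the Frobenius eigenvalues of $N$ and an imaginary quadratic field split at $p$. We may assume that its local degrees $n_w$ at the places $w\mid p$ are sufficiently divisible. Let $\gamma\in E$ be an eigenvalue of the $F$-linear Frobenius of $N$, and let $\kappa=\F_q(Z)$.

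It suffices to find, for each $\gamma$, an abelian variety over a finite extension of $\kappa$ whose Tate module is $(\calW_\ell\otimes_FE)^{\otimes_Er}$ twisted by $\gamma$. Indeed, the product of these varieties has good reduction over the corresponding cover of $Z$, and its Tate module has $\Sym^r\calW_\ell\otimes N_\ell$ as a summand. By Theorem \ref{rational} the inclusion and projection can be chosen motivated, and the resulting projector cuts out an abelian subscheme.

Let $a_w\le b_w$ be the generic slopes of $\mathcal B$ at $w$, and let $c_w$ be the slope of $\gamma$. The hypothesis says that $0\le ra_w+c_w$ and $rb_w+c_w\le1$. Over $\bar\kappa$, the $p$-divisible group of $\mathcal B\otimes_FE$ is isogenous to $\prod_w\mathbb X_w\times\mathbb X'_w$. Here the factors have complex multiplication by $E_w$ and slopes $a_w,b_w$, and the polarization pairs $\mathbb X_w$ with $\mathbb X'_{\bar w}$.

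Pick one place $w$ from each conjugate pair. For $1\le i\le r$, choose sets of embeddings $\Phi_{w,i}\subseteq\Phi'_{w,i}$ of $E_w$, of sizes $a_wn_w$ and $b_wn_w$, such that the $r$ differences $\Phi'_{w,i}\setminus\Phi_{w,i}$ are disjoint. This is possible because $r(b_w-a_w)\le1$. Up to isogeny, $\mathbb X_w$ and $\mathbb X_w'$ lift to characteristic zero with these CM types \cite[\S3.7]{CCO}. Use the dual lifts at $\bar w$. By the Serre--Tate theorem we get $r$ polarized lifts $B_1,\dots,B_r$ of $\mathcal B\otimes_FE$, up to isogeny, with their $E$-actions.

The lifts are defined over a finitely generated field $\Lambda$, which we embed in $\C$. At each embedding $\tau$ of $E$, the Hodge structure $\bigotimes_EH_1(B_i)$ has either one Hodge weight $m_\tau$ or two consecutive ones $m_\tau,m_\tau+1$. There are $(1-r(b_w-a_w))n_w$ embeddings of the first kind over $w$. Put $e_\tau=1$ at $(ra_w+c_w)n_w$ of them, and $e_\tau=0$ at all other $\tau$ over $w$. Put $e_{\bar\tau}=1-e_\tau$ for the first kind and $e_{\bar\tau}=0$ for the second.

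Twist by the rank one $E$-Hodge structure with Hodge weights $e_\tau-m_\tau$. The result is polarizable of weight $1$, with Hodge weights $0$ and $1$, so it is $H_1$ of an abelian variety. By Deligne's theorem on absolute Hodge classes \cite{De82}, this variety and the identification of its Tate module descend to a finite extension of $\Lambda$. Since $\sum_{\tau\mid w}(e_\tau-m_\tau)=c_wn_w$, the Shimura--Taniyama formula shows that the twist has Frobenius $\gamma$, up to a root of unity.

Choose a model of the lifts over a finitely generated ring, and a discrete valuation centred at the given point of characteristic $p$, with residue field finitely generated over $\kappa$. By the N\'eron--Ogg--Shafarevich criterion our abelian variety has potentially good reduction there. Specializing its reduction to a finite extension of $\kappa$ finishes the proof.
\end{proof}

\unit{Frobenius as a variable.} Let $H$ be motivic and put $M=h_1(A)$. The algebra $\fh\cap\End^0(A)$ is the Lie algebra of a $\Q$-group $I$, compact at infinity, which is a form of the connected centralizer of $\varpi$ in $H$. A maximal torus $T$ of $I$ is maximal in $H$, contains a power of $\varpi$, and splits over a CM field $E$.

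By Lemma \ref{serre} we may base change to the maximal real subfield $F$ of $E$, and we may enlarge $F$ whenever we wish. Then $T$ is a power of the norm one torus $E^1$, and we view $\varpi$ as a $p$-unit in $X_*(T)\otimes E^1\otimes\Q$. For $w\mid p$ put $\nu_w=w(\varpi)/2w(q)\in X_*(T)_\Q$. The slopes of $M$ are the numbers $\frac12+\ip\chi{\nu_w}$, where $\chi$ runs over the weights of $T$ on $M$. Call a $p$-unit $\varpi'$ \emph{admissible} if the corresponding numbers lie in $[0,1]$.

\begin{prop}\label{move}
Let $\alpha$ be a root, and let $\varpi'$ be admissible with $\varpi'/\varpi\in\alpha^\vee\otimes E^1\otimes\Q$. After enlarging $F$, there is a triple $(A',H',T')$ of the same kind, with the same root datum and weights and with Frobenius $\varpi'$, such that $(A,H)$ is bounded if $(A',H')$ is.
\end{prop}
\begin{proof}
We may assume $\varpi'\ne\varpi$. A root is a difference of weights, so $|\ip\alpha{\nu_w}|\le1$. After enlarging $F$, the reduction of a suitable CM type of $E$ is thus an abelian variety $B$ with $\varpi_B^2=\alpha(\varpi)$. Choose $B'$ likewise for $\varpi'$. Put $W=h_1(B)$ and $W'=h_1(B')$, which have rank $2$ over $F$.

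By Lemma \ref{hilbert}, two Hilbert families join $B$ and $B'$ to supersingular fibres. These fibres are $F$-linearly isogenous, and we rescale one polarization so that the isogeny respects the polarizations. At least one of the two families has non-constant Newton polygon.

\unit{Twisting.} An $F$-motive with an action of $\fsl_F(W)$ has the form $\bigoplus_r\Sym^rW\otimes_FN_r$. Replacing $W$ by another rank two object of determinant $F(1)$ is a tensor functor, which we call twisting. We can twist along both families.

Let $\fs\subseteq\fh$ be the subalgebra generated by the root spaces of $\pm\alpha$. It is defined over $F$, because complex conjugation sends $\alpha$ to $-\alpha$. The positive root spaces of $\fs_E$ and of $\fsl(W)_E$ are rank one $E$-motives with the same Frobenius. They are therefore isomorphic, and we get an isomorphism $\fsl(W)_E\cong\fs_E$ respecting the tori. The two conjugations $\sigma,\sigma'$ of this Lie algebra differ by an automorphism which acts on the root space by some $c\in E^\times$.

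\unit{The scalar $c$ is totally positive.} The algebra $\fsl_F(W)$ now acts on $M_E=M\otimes_FE$. The twists of $M_E$ at $B$ and $B'$ have Frobenius $\varpi$ and $\varpi'$. Both are admissible, so Lemma \ref{realize} realizes the twists by abelian schemes with $E$-action over both curves. On a curve with non-constant Newton polygon, choose a polarization $\psi_1$ inducing complex conjugation on $E$.

The annihilator of $\psi_1$ in $\fsl_F(\calW)$ is an $F$-submotive and a subalgebra. It contains the nonzero semisimple Lie algebra of the monodromy, so it is not solvable, and hence it is all of $\fsl_F(\calW)$. Thus $\psi_1$ can be twisted along both curves. It remains a polarization, since ampleness is constant in families of abelian varieties.

We obtain two polarizations of $A\otimes_FE$: the one induced by $\lambda$, and $\psi_1$. Their adjoint involutions restrict to $-\sigma$ and $-\sigma'$ on $\fs_E$. The polarizations differ by an $E$-linear endomorphism $u$ with positive real eigenvalues. So $\sigma\sigma'=\operatorname{Ad}(u)^{\pm1}$ on $\fs_E$, and every conjugate of $c$ is a ratio of eigenvalues of $u$.

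\unit{Conclusion.} Adjoin $\sqrt c$ to $F$ and rescale the root spaces. Then $\sigma=\sigma'$, so $\fsl_F(W)\cong\fs$ over $F$. Now twist $M$, $\lambda$ and $\fh$ themselves. By Lemma \ref{realize} we get polarized abelian schemes over covers of the two curves, with monodromy in $H$. They agree up to isogeny over the supersingular fibres of the Hilbert families. Let $(A',H')$ be the fibre at $B'$, and let $T'$ be generated by $(\ker\alpha)^\circ$ and $E^1\subseteq\SL(W')$. Its Frobenius is $\varpi\cdot\alpha^\vee(\varpi_{B'}/\varpi_B)=\varpi'$. Two applications of Proposition \ref{propagate} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
The admissible region in $X_*(T)_\Q$ is convex and stable under the Weyl group. So Proposition \ref{move} allows us to replace $\varpi$ by its orthogonal projection to a root hyperplane. Do this repeatedly, cycling through the simple roots. Each $\nu_w$ then converges to its central part.

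On each simple factor where the original $\nu_w$ is nonzero, the convex hull of its Weyl orbit contains a neighbourhood of $0$. After enough projections we can therefore delete the components of $\varpi$ along the simple coroots, one at a time, without leaving the admissible region. We may thus assume that $\varpi$ is central in $H$.

In that case $H=I_{\Ql}$. Since $I(\mathbb R)$ is compact, $I(\Q)\cap\End(A)[1/\ell]^\times$ is cocompact in $H(\Ql)$. So there are only finitely many pairs $(A_h,hH_0)$ up to isomorphism.
\end{proof}

\subsection{The Tate-linear hull}\label{sechull}

We use the following results on $p$-adic monodromy and rigidity.
\begin{enumerate}
\item[(a)] For an irreducible $Y\subseteq C$, the dimension $m(Y)$ of the monodromy group of its smooth locus is the same for all $\ell$ and for the overconvergent isocrystal \cite[1.2.1]{DA20}. It is monotone in $Y$.
\item[(b)] For a smooth variety over $C$, the local monodromy group at a point is the unipotent radical of the parabolic subgroup of the overconvergent group defined by the slope filtration (\cite{DA23} and \cite[3.4.4]{DvH}).
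\item[(c)] The monodromy group of $V(\fb)$ is $U(\fb)$ \cite[1.2]{Gr}.
\item[(d)] Suppose that a $p$-adic Lie group of automorphisms of the polarized $p$-divisible group at $y$ acts strongly nontrivially: the action of its Lie algebra on the Dieudonn\'e--Lie algebra of $C^{/y}$ has no trivial subquotient. Then every reduced irreducible closed formal subscheme of $C^{/y}$ which it preserves is Tate-linear. This is the rigidity theorem of Chai--Oort (\cite[\S4]{Ch24} and \cite[\S7]{DvH}).
\end{enumerate}

\begin{thm}\label{hull}
Let $Z\subseteq C$ be smooth, connected and locally closed. Let $Y\supseteq Z$ be maximal among the irreducible closed subvarieties of $C$ with $m(Y)=m(Z)$. Then $Y$ has the three properties of Theorem \ref{introhull}.
\end{thm}
\begin{proof}
Property (2) follows from (a). For (1), let $y$ be a point of the normalization of $Y$. Let $P$ be the $\Q$-torus generated by a power of $\varpi_y$, and choose $\ell$ such that $P$ splits over $\Ql$. Let $H$ be the identity component of the intersection of $\Sp_{2g}$ with the arithmetic $\ell$-adic monodromy group of $Y$. It contains $P_{\Ql}$, and by Theorem \ref{rational} it is motivic at every smooth point.

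By Theorem \ref{bounded} and Proposition \ref{propagate}, the closure $X$ of the $H(\Ql)$-orbit of $Y$ in $\widetilde\calS/H_0$ is of finite type. Its components lie generically over $C$ and have monodromy in $H$. That monodromy is semisimple, so its identity component lies in the derived group of $H$, which has dimension $m(Y)$. By maximality, $Y$ is the image of a component of $X$, intersected with $C$.

The torus $P$ is compact at infinity, so $P(\Z[1/\ell])$ is cocompact in $P(\Ql)$. It therefore contains an element $\gamma$ such that $\chi(\gamma)$ is not a root of unity for any nontrivial weight $\chi$ of $P$ on $\End(h_1(\calA_y))$. The Hecke operator $\gamma\in H(\Ql)$ fixes a lift of $y$ to $\widetilde\calS$ and preserves the preimage of $X$. So it permutes the finitely many formal branches of $X$ at $y$, and a power of $\gamma$ preserves the branch of $Y$ defined by $y$.

This action is the one induced by $\gamma^{\pm1}$ on the $p$-divisible group. The weights of $P$ on the Dieudonn\'e--Lie algebra of $C^{/y}$ have nonzero slope, so they are nontrivial. By (d) the branch is Tate-linear. This proves (1), and shows that the normalization of $Y$ is smooth and unramified over $C$.

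For (3), the formal scheme $Z^{/x}$ lies in some branch $V(\fb')$ of $Y$. So an \'etale neighbourhood of $x$ in $Z$ maps to the normalization of $Y$. By (2) and (b) the two local monodromy groups agree. By (c) this means $U(\fb)=U(\fb')$, so $\fb=\fb'$.
\end{proof}

\begin{prop}\label{orbit}
For suitable $y\in Y(k)$ and $\ell$, the variety $Y$ is a component of the closure in $C$ of the $H(\Ql)$-orbit of $y$.
\end{prop}
\begin{proof}
Choose a smooth point $y$ at which $P$ is a maximal torus of $H$. Such points exist, and the condition does not depend on $\ell$ \cite{DA20}. Choose $\ell$ splitting $P$, so that $H$ is split. Let $X_1$ be a component through $y$ of the closure of the orbit of $y$, and let $\fh_1\subseteq\fh$ be the reductive Lie algebra given by its arithmetic monodromy.

The closure is Hecke-stable and has finitely many components. So the $H(\Ql)$-conjugates of $\fh_1$ form finitely many $H_0$-orbits. The normalizer of $\fh_1$ is thus reductive and cocompact in a split group, and it must contain the derived group. Hence $\fh_1$ is an ideal containing a Cartan subalgebra, and $\fh_1=\fh$.

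The components of $X$ are the Hecke translates of $Y$, so $X_1$ lies in one of them, say $Y'$. As in the previous proof, the branches of $X_1$ and $Y'$ at $y$ are Tate-linear. Two nested branches have the same local monodromy by (a) and (b), so they coincide by (c). Thus $X_1=Y'$, and by Hecke stability the closure of the orbit is all of $X$.
\end{proof}

\begin{cor}\label{ordinary}
If $C$ is the ordinary locus, then $Y$ is a component of the ordinary locus of the reduction of a special subvariety. Its generic Mumford--Tate group is a $\Q$-form of the connected arithmetic $\ell$-adic monodromy group of $Z$, for every $\ell$. If $Z$ is Tate-linear at one point, then $Z$ is open in $Y$.
\end{cor}
\begin{proof}
Take $y$ and $\ell$ as in Proposition \ref{orbit}, and let $\widetilde A$ be the canonical lift of $\calA_y$. Frobenius lifts to $\widetilde A$ and its slope decomposition is the Hodge decomposition, so the Mumford--Tate group of $\widetilde A$ is the Frobenius torus. The Hodge classes on powers of $\widetilde A$ are therefore a $\Q$-form of the Tate classes. They reduce to motivated classes, so the two $\Q$-forms coincide.

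By Theorem \ref{rational}, the connected arithmetic monodromy group of $Y$ is then cut out by Hodge classes. It descends to a reductive $\Q$-group $G$ containing the Mumford--Tate group of $\widetilde A$. This group defines a Shimura subvariety which contains the $H(\Ql)$-orbit of $\widetilde A$. By Proposition \ref{orbit}, the reduction of one of its components contains $Y$.

The monodromy of each component of this reduction lies in the generic Mumford--Tate group, which lies in $G$. By maximality $Y$ is one of the ordinary components, and the generic Mumford--Tate group is $G$. The varieties $Z$ and $Y$ have the same connected geometric monodromy and share a Frobenius element, so they have the same connected arithmetic monodromy. Independence of $\ell$ follows from Theorem \ref{rational}.

Finally, if $Z^{/x}$ is Tate-linear, then it is a branch of $Y$ by (c) and Theorem \ref{hull}. Hence $\dim Z=\dim Y$.
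\end{proof}

\end{document}
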